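\documentclass[preprint,aps,eqsecnum]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\Proof#1{\noindent{\bf Proof#1:} }
\def\endProof{\hfill$\Box$\medskip}
\def\mat#1#2#3#4{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\vr{\varrho}
\def\bz{\bar\zeta}
\def\DD{\mathbb D}
\def\LL{\mathcal L}
\def\II{\mathcal I}
\def\RR{\mathcal R}
\def\bA{\mathbf A}
\def\bl{\mathbf l}
\def\bfm{\mathbf m}
\def\tp{\tilde\phi}

\begin{document}

\title{Conservation laws, horizon instability, and mode stability
of extremal Kerr--Newman black holes using potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rotating extremal Kerr--Newman black holes are shown to be linearly unstable
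under coupled gravitational and electromagnetic perturbations, although they
have no unstable modes. The analysis uses a joint first-order system for two
Weyl curvature components and two spin coefficients that act as their
potentials. Adjoint-symmetries of this system at the frequency of the horizon
yield conserved charges with no flux through the horizon. Such a charge exists
for every value of the rotation, and it is nonzero for generic compactly
supported solutions of the linearized Einstein--Maxwell equations. For these
solutions the gauge-invariant curvature and connection components are
unbounded, with no further derivatives taken. Unless they grow exponentially
somewhere, they grow along the horizon at least as a positive power of advanced
time, and every power below $3/2$ is exceeded when $a^2\ge M^2/7$. In contrast,
every outgoing mode with nonzero frequency in the closed upper half-plane is
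pure gauge. This includes the superradiant frequencies and their threshold.
\end{abstract}

\maketitle

\section{Introduction}

The linear stability of a black hole can be examined at two levels. One is mode
stability, meaning the absence of outgoing solutions that oscillate or grow
exponentially in time. The other is boundedness of the solutions that evolve
from localized data. At a degenerate horizon the two answers can differ, and
conservation laws are the usual reason.

For the Kerr--Newman black hole, gravitational and electromagnetic perturbations
are coupled. Chandrasekhar \cite{Cha} reduced them to a first-order system which
he was unable to separate. Progress then came from numerical work \cite{DGS},
from physical-space equations \cite{Gio}, and from a proof of linear stability
for small charge and rotation \cite{He}. Recently Hintz \cite{Hin} separated the
equations and proved mode stability in the subextremal range $a^2+Q^2<M^2$. The
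separation has since been extended to a cosmological constant \cite{Yos,Zha} and
to the Pleba\'nski--Demia\'nski family \cite{GO,FY}.

Extremal black holes, $a^2+Q^2=M^2$, behave differently. Aretakis \cite{Are}
found conserved quantities on their horizons that obstruct the decay of scalar
waves. Gravitational analogs are known at the two ends of the extremal family,
namely Kerr \cite{LR} and Reissner--Nordstr\"om \cite{LMRT,Ape}. In the latter
case the extreme curvature component fails to decay, and growth is found in its
transversal derivatives. For extremal Kerr, faster growth of non-axisymmetric
fields was derived by matched asymptotics \cite{CGZ,GZ}, and Gajic \cite{Gaj}
gave a rigorous treatment for scalar waves. Teixeira da Costa \cite{TdC} proved
mode stability of extremal Kerr away from the superradiant threshold. To our
knowledge, neither mode stability nor an instability has been proved for the
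coupled perturbations of an extremal black hole with both charge and rotation.

In this paper we prove both. Our strategy has a parallel in the work of Anco \& The
\cite{AT} on Maxwell's equations. They pass to a first-order joint system of
potentials, fix its gauge, and map its symmetries to adjoint-symmetries. This
produces conserved currents that depend on the potentials, without the use of a
Lagrangian. Here the joint system is Chandrasekhar's, the potentials are two
spin coefficients, and the gauge is fixed by the electromagnetic field. The
corresponding map turns outgoing modes into adjoint-symmetries. A single family
of adjoint-symmetries then controls both problems. Its behavior as the frequency
approaches that of the horizon gives the instability, and its Laplace transform
gives mode stability.

The separation of variables is due to Hintz and is not claimed as new. We prove
the version we need, since we use it with sources and at extremality. The
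transform in Sec.~\ref{sec:mode} follows the method of Whiting \cite{Whi}, as
developed for real frequencies in \cite{SR,AMPW,TdC,PV}. The idea of deducing
growth from a singularity at the threshold frequency is that of \cite{CGZ}, and
the proof that our charges are nontrivial uses Wald's adjoint operators
\cite{Wal}.

The joint system and its adjoint-symmetries are set out in
Sec.~\ref{sec:prelim}. In Sec.~\ref{sec:cons} we construct the conserved charges
and prove our main result, that every rotating extremal Kerr--Newman black hole
is linearly unstable. Mode stability is proved in Sec.~\ref{sec:mode}. Some
remaining questions are listed in Sec.~\ref{sec:concl}.

\section{Preliminaries}
\label{sec:prelim}

We scale the mass to $M=1$ and assume throughout
\begin{equation}
a>0,\qquad Q>0,\qquad a^2+Q^2=1 .
\end{equation}
Other signs, and a magnetic charge, reduce to this case by a reflection and a
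duality rotation. In Boyer--Lindquist coordinates $(t,r,\theta,\phi)$ put
\begin{gather*}
\vr=r-1,\quad \Delta=\vr^2,\quad \zeta=r-ia\cos\theta,\quad
\Sigma=|\zeta|^2,\quad p=ia\sin\theta,\\
\Omega=\frac{a}{1+a^2},\qquad \mu=\frac{3}{2Q},\qquad \gamma=\frac{Q^2}{a^2}.
\end{gather*}
Let $t_\pm=\pm t-r_*$ and $\phi_\pm=\pm\phi-\phi_*$, where
$dr_*=(r^2+a^2)dr/\Delta$ and $d\phi_*=a\,dr/\Delta$. The metric has the same
form in the two charts $(t_\pm,r,\theta,\phi_\pm)$, which we call the sectors
$\pm$. The coordinates $v=-t_-$ and $\tp=-\phi_-$ are regular on the future
horizon $\vr=0$. In either sector we write $\partial_t,\partial_\phi$ for
$\partial_{t_\pm},\partial_{\phi_\pm}$ and use the principal null frame
\begin{equation}
\bl=\partial_r,\qquad \mathbf n=\frac{2\mathcal K-\Delta\partial_r}{2\Sigma},
\qquad \bfm=\frac{\partial_\theta+i\mathcal Q}{\sqrt2\,\bz},
\end{equation}
with $\mathcal K=(r^2+a^2)\partial_t+a\partial_\phi$ and
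$\mathcal Q=a\sin\theta\,\partial_t+\csc\theta\,\partial_\phi$.

\subsection{The joint system}

Under a perturbation $(\dot g,\dot F)$ we keep the frame aligned with the
principal null directions of the electromagnetic field, so that
$\phi_0=\phi_2=0$. The Newman--Penrose scalars
\begin{equation}
W_\pm=(\Psi_0,\Psi_1,\kappa,\sigma)
\end{equation}
of each sector vanish on the background, so their linearizations are gauge
invariant. In this frame $\kappa,\sigma$ are components of $\nabla F$ divided by
$\phi_1$. The frame of sector $-$ is smooth across the future horizon, and its
$\Psi_0$ is the component usually called $\Psi_4$. In sector $+$, regularity on
the horizon means that $\Delta^2\Psi_0,\Delta^2\kappa,\Delta\Psi_1,\Delta\sigma$
are smooth there.

Introduce the operators
\[
D=\partial_r,\quad D^\dagger=\Delta\partial_r-2\mathcal K+4\vr,\quad
L=\partial_\theta-i\mathcal Q+2\cot\theta,\quad
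L^\dagger=\partial_\theta+i\mathcal Q-\cot\theta,
\]
and the matrices $J=\operatorname{diag}(1,-1)$, $N=\operatorname{diag}(1,2)$,
\[
\DD=\mat{-L^\dagger}{D}{D^\dagger}{L},\quad
\DD'=\mat{L}{-D}{D^\dagger}{L^\dagger},\quad
C=\mat{-p}{1}{-\Delta}{-p},\quad
C'=\mat{-p}{-1}{\Delta}{-p}.
\]
Chandrasekhar's equations \cite[Sec.~111]{Cha} for
$K=(\kappa/(\sqrt2\zeta^2),\,\bz\sigma/\zeta^2)$ and
$\Phi=(\Psi_0,\sqrt2\zeta\Psi_1)$ are
\begin{align}
(\DD+3C/\zeta)K&=(\bz/\zeta^2)N\Phi, \label{ch1}\\
(\DD'+3JC'/\zeta)\Phi&=-2\big[3(1-Q^2/\bz)J+Q^2\zeta/\bz^2\big]K. \label{ch2}
\end{align}
The pair (\ref{ch1}) comes from the Ricci identities and Maxwell's equations,
and it exhibits $K$ as a potential for $\Phi$. The pair (\ref{ch2}) consists of
two Bianchi identities. In terms of $U=\zeta K$ and $V=\bz\Phi/(2Q)$ they read
$E^e=E^o=0$, where
\begin{align}
E^e&=\DD U+\frac2\zeta N(CU-QV),\\
E^o&=\DD'V+\Big(\frac{3J}{\zeta}-\frac1{\bz}\Big)(C'V-QU)
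+\frac{3\bz}{Q\zeta}JU .
\end{align}

Define a $2\times2$ array $\psi=(\psi_{ij})$, with
$\psi^o=(\psi_{21},\psi_{12})$ and $\psi^e=(\psi_{22},-\psi_{11})$, by
\begin{equation}
U=(\zeta-Q^2)\psi^o-QC'\psi^e,\qquad V=(\bz-Q^2)\psi^e-QC\psi^o. \label{mix}
\end{equation}
Put $h=2Qa^{-2}\partial_t$, $M_r=\mu-(r-Q^2)h$, $M_\theta=\mu+ia\cos\theta\,h$,
and
\[
\mathbf R=\mat{-M_r}{D^\dagger-Q\Delta h}{D+Qh}{M_r},\qquad
\bA=\mat{-M_\theta}{-L+Qph}{L^\dagger+Qph}{M_\theta}.
\]
Let $\LL=\mathbf R-\bA$, where $\mathbf R$ acts on the first index of $\psi$ and
$\bA$ on the second.

\begin{prop}\label{prop:sep}
The transformation (\ref{mix}) is invertible for $r>0$, and the joint system is
equivalent to $\LL\psi=0$. More precisely, for any $\psi$, write $G=\LL\psi$,
$G^e=(G_{22},G_{11})$ and $G^o=(G_{21},G_{12})$. Then
\begin{equation}
E^e=(\zeta-Q^2)G^e+QCJG^o,\qquad E^o=(\bz-Q^2)G^o+QJC'G^e. \label{EG}
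\end{equation}
\end{prop}

\Proof{} We have $CC'=C'C=\Delta+p^2$ and
$|\zeta-Q^2|^2-Q^2(\Delta+p^2)=a^2\Sigma$. Hence
\begin{equation}
a^2\Sigma\psi^o=(\bz-Q^2)U+QC'V,\qquad
a^2\Sigma\psi^e=(\zeta-Q^2)V+QCU, \label{inv}
\end{equation}
and (\ref{EG}) is invertible in the same way. From (\ref{mix}),
\[
CU-QV=\zeta[C\psi^o-Q(\bz-1)\psi^e],\qquad
C'V-QU=\bz[C'\psi^e-Q(\zeta-1)\psi^o].
\]
Matrix multiplication gives $[\DD,\zeta]=JC$, $[\DD',\bz]=C'$, and
\begin{align*}
\DD C'&=-CJ\DD'+2\Sigma\partial_t-2(\bz-1)N,\\
\DD'C&=-JC'\DD+(2\Sigma\partial_t-3\bz+3)J+\zeta-1 .
\end{align*}
Substitution into $E^e,E^o$ yields
\begin{align*}
E^e&=(\zeta-Q^2)\DD\psi^o+QCJ\DD'\psi^e+3C\psi^o-2Q\Sigma\partial_t\psi^e,\\
E^o&=(\bz-Q^2)(\DD'\psi^e+2\mu J\psi^o)+QJC'\DD\psi^o
-2Q\Sigma J\partial_t\psi^o .
\end{align*}
Writing out $\LL\psi$ gives $G^e=\DD\psi^o-hV$ and
$G^o=\DD'\psi^e+J(2\mu\psi^o-hU)$. With these and (\ref{inv}), the right sides
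of (\ref{EG}) become the two expressions just found.
\endProof

\subsection{Angular and radial equations}

On fields proportional to $e^{-i\omega t_\pm+im\phi_\pm}$ the angular operator
is $\bA(\omega,m)=\bA_0+\omega B$, with
\[
\bA_0=\mat{-\mu}{\mathcal D^T}{\mathcal D}{\mu},\qquad
B=\frac1a\mat{-2Q\cos\theta}{(1+Q^2)\sin\theta}{(1+Q^2)\sin\theta}{2Q\cos\theta}.
\]
Here $\mathcal D=\partial_\theta-m\csc\theta-\cot\theta$, and the transpose is
taken with respect to $\sin\theta\,d\theta$. The two components have spin
weights $1$ and $2$.

\begin{lem}\label{lem:ang}
(i) $\bA_0$ is self-adjoint, and each of its eigenvalues $\lambda_0$ satisfies
$\lambda_0=-\mu$ or $\lambda_0^2\ge\mu^2+4$.
(ii) $B^2=4\gamma+a^2\sin^2\theta$.
(iii) $\bA(\omega,m)$ equals its transpose, is unitarily equivalent to
$\bA(-\omega,-m)$, and has a complete system of root vectors.
\end{lem}

\Proof{} The operator $\mathcal D$ raises spin weight on the round sphere. Thus
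$\bA_0^2-\mu^2$ has the eigenvalues $(l-1)(l+2)$, $l\geq1$. Its kernel lies in
the first component, where $\bA_0=-\mu$. Part (ii) is immediate. The equivalence
in (iii) is given by $\theta\to\pi-\theta$ and conjugation by $J$. Completeness
follows from Keldysh's theorem \cite[Ch.~V]{GK}: a bounded perturbation of a
self-adjoint operator whose resolvent lies in a Schatten class has a complete
system of root vectors.
\endProof

For the radial operator put
\begin{equation}
\tau=-2i\omega,\qquad \Pi=-2i(1+a^2)(\omega-m\Omega),\qquad h=Q\tau/a^2 .
\label{tauPi}
\end{equation}
For $s=\pm\frac32$ let $\nu=s/Q-Q\tau$, and let $\RR(s,\tau,\Pi)$ denote the
system
\begin{equation}
\begin{aligned}
x'&=-Qhx+(\lambda-\nu+h\vr)z,\\
\vr^2z'&=(\lambda+\nu-h\vr)x+\big(\tau\vr^2/a^2+(2\tau-2s-1)\vr+\Pi\big)z .
\end{aligned}\label{rad}
\end{equation}
The eigenvalue equation $\mathbf R(x,z)=\lambda(x,z)$ is
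$\RR(\frac32,\tau,\Pi)$. A field proportional to $e^{-i\omega v+im\tp}$ has the
labels $(-\omega,-m)$ in sector $-$, so it obeys $\RR(\frac32,-\tau,-\Pi)$.

The next lemma relates solutions to adjoint-symmetries, that is, to solutions of
the formal adjoint equation. Both parts follow by differentiation.

\begin{lem}\label{lem:adj}
(i) If $(x,z)$ solves $\RR(-s,-\tau,-\Pi)$ and $(X,Z)$ solves $\RR(s,\tau,\Pi)$,
then $xX-\vr^2zZ$ is constant. Hence each system is the adjoint of the other.
(ii) Let $\mathcal E=e^{\tau\vr-\Pi/\vr}\vr^{2\tau}$. The map
\begin{equation}
(x,z)\mapsto(X,Z)=\mathcal E\,(\vr^{1-2s}z,\ \vr^{-1-2s}x) \label{map}
\end{equation}
takes solutions of the first system to solutions of the second.
\end{lem}

In terms of $Y=(x,\vr z)$, the system (\ref{rad}) is
\begin{equation}
\vr Y'=\left[\mat{0}{\lambda-\nu}{\lambda+\nu}{2\tau-2s}
+\frac{\tau\vr}{a^2}\mat{-Q^2}{Q}{-Q}{1}
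+\frac{\Pi}{\vr}\mat0001\right]Y. \label{Y}
\end{equation}
Call the first matrix $A$. Its eigenvalues are
\begin{equation}
\alpha_\pm=\tau-s\pm\delta,\qquad
\delta^2=\lambda^2-\mu^2-4a^2\omega^2+\tfrac94,\qquad \re\delta\ge0. \label{delta}
\end{equation}

We use the standard theory of an irregular singular point of rank one with two
distinct leading eigenvalues \cite{Was,Olv}. There is a basis of solutions with
the formal asymptotic expansions. The solution that is recessive along a ray
keeps its expansion in a sector of opening $3\pi$, centered on its ray of
fastest relative decay, and it depends holomorphically on the parameters. For
$\tau\ne0$ this gives the \emph{outgoing} solution
\begin{equation}
Y^{\rm out}\sim\vr^{-2s}(1,Q),\qquad \vr\to\infty,\quad |\arg(\tau\vr)|<3\pi/2,
\label{out}
\end{equation}
while a second solution behaves as $e^{\tau\vr}$ times a power. For $\Pi\neq0$
there is a solution behaving as $e^{-\Pi/\vr}$ times a power as $\vr\to0$ with
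$|\arg(\Pi/\vr)|<3\pi/2$, while a second has a power series expansion. For
$\Pi=0$ the horizon is a regular singular point with exponents $\alpha_\pm$.

\begin{lem}\label{lem:thr}
Let $\omega=m\Omega\ne0$ and let $\lambda$ be real. Then $\alpha_\pm$ are not
integers, and $Y^{\rm out}$ is not a power of $\vr$ times a function holomorphic
at $\vr=0$.
\end{lem}

\Proof{} Here $\tau$ is imaginary and nonzero, and $\delta^2$ is real. If
$\delta$ is real then $\im\alpha_\pm\neq0$. If $\delta$ is imaginary then
$\re\alpha_\pm=-s$. In both cases $\alpha_\pm\notin\mathbb Z$.

Suppose $Y^{\rm out}=\vr^\alpha H$ with $H$ holomorphic at $0$. Then $H$ is
entire and $\alpha$ is congruent to $\alpha_+$ or $\alpha_-$ modulo $\mathbb Z$.
The sector in (\ref{out}) covers the whole plane, so $H$ is a polynomial and
$\alpha+\deg H=-2s\in\mathbb Z$. This is a contradiction.
\endProof

\section{Conservation laws and horizon instability}
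\label{sec:cons}

In this section we work in sector $-$.

\begin{defn}
A \emph{compact perturbation} is a solution of the linearized Einstein--Maxwell
equations for $t\ge0$, smooth up to the future horizon, whose Cauchy data on
$t=0$ have compact support in $r>1$.
\end{defn}

Fix $m\ne0$ and an eigenvalue $\lambda$ of $\bA(-m\Omega,-m)$, and let $\delta$
be given by (\ref{delta}) at $\omega=m\Omega$. The eigenvalue is real. It is
also simple, because the solution regular at $\theta=0$ is unique up to scale.
So $\lambda$ and a real eigenfunction $S=(S_1,S_2)$ continue holomorphically to
an eigenpair of $\bA(-\omega,-m)$ for $\omega$ near $m\Omega$. Let $(X,Z)$ be
the outgoing solution of $\RR(-\frac32,\tau,\Pi)$. By Lemmas~\ref{lem:ang} and
\ref{lem:adj},
\begin{equation}
\chi_{1j}=-e^{i\omega v-im\tp}ZS_j,\qquad \chi_{2j}=e^{i\omega v-im\tp}XS_j
\end{equation}
is an adjoint-symmetry of $\LL\psi=0$.

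Choose a smooth function $\vartheta(t)$ that vanishes near $t=0$ and equals $1$
for $t\ge1$. For a compact perturbation, $\LL(\vartheta\psi)$ has compact
support in $r>1$. We define
\begin{equation}
\II(\omega)=\int\chi\cdot\LL(\vartheta\psi)\,\sin\theta\,dv\,dr\,d\theta\,d\tp,
\qquad \II=\II(m\Omega).
\end{equation}
This is independent of $\vartheta$ and is continuous in $\omega$. By finite
speed of propagation, $v$ is bounded below and $r\le v+{\rm const}$ on the
support of $\vartheta\psi$.

\subsection{Main results}

We state four theorems and their corollary first, and prove them in the next
subsection.

\begin{thm}{\bf (Conserved charge)}\label{thm:cons}
Suppose $\re\delta<\frac32$, and let $\LL_v$ be the coefficient of $\partial_v$
in $\LL$. Then, at $\omega=m\Omega$ and for all large $v$,
\begin{equation}
\int_{v={\rm const},\ r>1}\chi\cdot\LL_v\psi\,\sin\theta\,dr\,d\theta\,d\tp=\II .
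\end{equation}
\end{thm}

Unlike the quantities of Aretakis, this charge is an integral over the whole
exterior. Its weight is a confluent hypergeometric function that is not smooth
at the horizon.

\begin{thm}{\bf (Existence for all rotation)}\label{thm:delta}
Let $\eta=2a^2/(1+a^2)$. For $m=2$ there is an eigenvalue $\lambda$ with
\begin{equation}
\delta^2\le\frac94-f(\eta),\qquad
f(\eta)=\frac{2\eta\,(567-581\eta+144\eta^2)}{21\,(5-3\eta)} . \label{f}
\end{equation}
In particular, $\re\delta<\frac32$ for all $0<a<1$, and $\re\delta=0$ if
$a^2\ge\frac17$.
\end{thm}

\begin{thm}{\bf (Nontriviality)}\label{thm:nontriv}
For every $m\neq0$ and every $\lambda$ there is a real compact perturbation with
$\II\ne0$.
\end{thm}

\begin{thm}{\bf (Growth)}\label{thm:growth}
Suppose $\re\delta<\frac32$. Consider a compact perturbation with $\II\ne0$.
Then either $\sup_{r\ge1}|W_-|$ fails to be $O(e^{\epsilon v})$ for some
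$\epsilon>0$, or
\begin{equation}
\limsup_{v\to\infty}\ v^{-\beta}\max_{r=1}|W_-|=\infty
\qquad\text{for every }\beta<\tfrac32-\re\delta . \label{growth}
\end{equation}
\end{thm}

\begin{cor}{\bf (Instability)}
On every extremal Kerr--Newman black hole with $aQ\ne0$, the gauge-invariant
quantity $W_-$ is unbounded for all real compact perturbations outside a proper
linear subspace. If such a perturbation grows subexponentially, then
(\ref{growth}) holds for every
\[
\beta<\tfrac32-\sqrt{\max\{0,\tfrac94-f(\eta)\}} .
\]
This bound is positive for all $a$. It equals $\frac32$ for $a^2\ge\frac17$, and
it is asymptotic to $\frac{36}5a^2$ as $a\to0$.
\end{cor}

\subsection{Proofs}

\Proof{ of Theorem \ref{thm:cons}} Write $\psi_i=(\psi_{i1},\psi_{i2})$. Since
$\chi$ is an adjoint-symmetry, $\chi\cdot\LL\psi\,\sin\theta$ is a total
divergence for any $\psi$. The $v$-component of the current is
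$\chi\cdot\LL_v\psi\,\sin\theta$, and its $r$-component is
\[
e^{i\omega v-im\tp}\,(X\,S\cdot\psi_1-\vr^2Z\,S\cdot\psi_2)\sin\theta .
\]
By (\ref{delta}) with $s=-\frac32$, we have $(X,\vr Z)=O(\vr^c)$ at the horizon
for some $c>0$. So the density is integrable and the flux through $\vr=0$
vanishes. Now apply the divergence theorem to $\vartheta\psi$.
\endProof

\Proof{ of Theorem \ref{thm:delta}} By Lemma~\ref{lem:ang}(iii) we may use the
self-adjoint operator $\bA=\bA(2\Omega,2)$, for which $a\omega=\eta$. Put
$u=\cos\theta$ and take the smooth trial field
\[
S_*=\big(Q(1-u)\sin\theta,\ -(1-u)^2\big).
\]
We have $\mathcal D[(1-u)\sin\theta]=-(1-u)^2$ and
$\mathcal D^T(1-u)^2=-4(1-u)\sin\theta$. Therefore
\[
\bA S_*=\Big(\big[-\tfrac32+\eta(3+u)\big](1-u)\sin\theta,\ \
\big[-\mu+3Q-Q\eta(3+u)\big](1-u)^2\Big).
\]
The weights $(1-u)^3(1+u)$ and $(1-u)^4$ on $[-1,1]$ have masses $\frac85$ and
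$\frac{32}5$. The respective means of $3+u$ are $\frac83$ and $\frac73$, and
those of $(3+u)^2$ are $\frac{152}{21}$ and $\frac{116}{21}$. Hence
\[
\frac{\|\bA S_*\|^2}{\|S_*\|^2}-\mu^2
=\frac{-36a^2+(20-56Q^2)\eta+\frac1{21}(152+464Q^2)\eta^2}{4+Q^2}.
\]
With $a^2=\eta/(2-\eta)$ and $Q^2=1-a^2$, the right side equals
$4\eta^2-f(\eta)$. Some eigenvalue has
$\lambda^2\le\|\bA S_*\|^2/\|S_*\|^2$, so (\ref{f}) follows from (\ref{delta}).

The quadratic factor of $f$ decreases on $[0,1]$ to the value $130$, so $f>0$.
The inequality $f\ge\frac94$ is equivalent to
$1152\eta^3-4648\eta^2+5103\eta-945\ge0$. This cubic is concave on $[0,1]$ and
is positive at $\eta=\frac14$ and $\eta=1$. Finally, $\eta\ge\frac14$ means
$a^2\ge\frac17$.
\endProof

\Proof{ of Theorem \ref{thm:nontriv}} Let $T^{ab}$ be a smooth, symmetric,
divergence-free tensor with compact support in $r>1$. Solve the linearized
equations with source $T$ and no electric current, taking the retarded solution
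in harmonic and Lorenz gauge. After a time translation, this is a compact
perturbation to the future of the source. Its field $\psi$ satisfies an equation
$\LL\psi=j$. Since $(1-\vartheta)\psi$ has compact support, $\II$ is the
integral of $\chi\cdot j$. We must choose $T$ so that this integral is nonzero.
We may allow complex $T$, since its real or imaginary part will then serve.

The Newman--Penrose equations behind (\ref{ch1}) and (\ref{ch2})
\cite[Sec.~4.12]{PR} contain $T$ only through $T_{\bl\bl}$, $T_{\bl\bfm}$ and
$T_{\bfm\bfm}$. The component $T_{\bfm\bfm}$ occurs only in the second Bianchi
identity, which is the second component of $E^o$. It enters as
$(\partial_r+1/\bz)T_{\bfm\bfm}$ times a smooth nonvanishing factor. Inverting
(\ref{EG}), we find that the coefficient of this component of $E^o$ in
$\chi\cdot G$ is $e^{i\omega v-im\tp}\mathcal N/(a^2\Sigma)$, where
\begin{equation}
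\mathcal N=QXS_2-Z\big[(\zeta-Q^2)S_2-QpS_1\big].
\end{equation}
Integration by parts now gives $\II=\int k_{ab}T^{ab}\,d{\rm vol}$ with
\[
k^{ab}=b_1\bl^a\bl^b+b_2\bl^{(a}\bfm^{b)}+b_3\bfm^a\bfm^b,\qquad
b_3=P_1\mathcal N .
\]
Here $P_n$ denotes an operator of order $n$ in $\partial_r$ alone, whose
coefficients are smooth across the horizon and whose leading coefficient does
not vanish.

Let $\mathcal Tk$ be the linearization of the Weyl component $\bar\Psi_0$ in the
direction $k$. It has boost weight $2$ and spin weight $-2$. Each derivative or
background spin coefficient changes one of these weights by one unit, and the
background curvature has weight zero. So $\mathcal Tk$ depends only on
$k_{\bl\bl}$, $k_{\bl\bar\bfm}$ and $k_{\bar\bfm\bar\bfm}$, and the last of
these enters through an operator $P_2$. For our tensor $k$ the first two
components vanish. Hence $\mathcal Tk=P_3\mathcal N$.

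We claim that $\mathcal N$ is not smooth at $\vr=0$. The vector $(X,\vr Z)$ is a
sum of convergent Frobenius series, possibly with logarithms. Their exponents
are not integers, by Lemma~\ref{lem:thr}. Take one class of exponents modulo
$\mathbb Z$ that occurs, and let $\vr^\alpha(\log\vr)^n(y_1,y_2)$ be its leading
term. Then $(y_1,y_2)$ is an eigenvector of $A$, so
$\alpha y_1=(\lambda-\nu)y_2$ and therefore $y_2\ne0$. The coefficient of
$\vr^{\alpha-1}(\log\vr)^n$ in $\mathcal N$ is
\[
-y_2\big[a^2S_2-ia(S_2\cos\theta+QS_1\sin\theta)\big].
\]
The bracket has real part $a^2S_2$. If $S_2$ vanished identically, the first row
of the angular equation would give $S_1=0$. This proves the claim.

Solutions of $P_3\mathcal N=0$ are smooth across the horizon, so $\mathcal Tk$
is nonzero somewhere in $r>1$. Choose a test function $\varphi$ with
$\int\varphi\,\mathcal Tk\,d{\rm vol}\neq0$, and put $T=\mathcal T^T\varphi$.
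This tensor is divergence-free because $\mathcal T$ annihilates pure gauge
perturbations, and it gives $\II\ne0$.
\endProof

\Proof{ of Theorem \ref{thm:growth}} Suppose that $W_-=O(e^{\epsilon v})$ for
all $\epsilon>0$, and that $W_-=O(v^\beta)$ on the horizon with $\beta\ge0$. By
(\ref{inv}) and the support property, $\psi$ obeys the same bounds. We show that
$\beta\ge\frac32-\re\delta$.

Take $\omega=m\Omega+i\epsilon$ with $\epsilon$ small, so that
$\Pi=2(1+a^2)\epsilon>0$. All constants below are independent of $\epsilon$. Put
\[
(x,z)=\int e^{i\omega v-im\tp}\,\vartheta\,(S\cdot\psi_1,\ S\cdot\psi_2)
\sin\theta\,dv\,d\theta\,d\tp .
\]
These functions are continuous for $\vr\ge0$ and decay exponentially as
$\vr\to\infty$. They satisfy $\RR(\frac32,-\tau,-\Pi)$ with a compactly
supported source. The identity of Lemma~\ref{lem:adj}(i), with this source
included, gives
\begin{equation}
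\II(\omega)=-\lim_{\vr\to0}\,(xX-\vr^2zZ). \label{green}
\end{equation}
On the horizon the first row of $\LL\psi=0$ contains no $r$-derivative, and its
transform is $\Pi z(0)=(\lambda+\mu+Q\tau)x(0)$. The factor on the right stays
away from zero, since its imaginary part tends to $-2Qm\Omega$. Hence
\begin{equation}
|x(0)|+\Pi|z(0)|\le c\,\Pi|z(0)|\le c'\,\Pi^{-\beta}. \label{hor}
\end{equation}

It remains to estimate $Y=(X,\vr Z)$, which is uniformly bounded at $\vr=1$. Fix
$b<\frac32-\re\delta$. At $\epsilon=0$ both eigenvalues of $A$ have real part
greater than $b$. So we can choose a Hermitian norm in which
$\re\langle AY,Y\rangle\ge b|Y|^2$ at $\epsilon=0$. Then (\ref{Y}) gives
\[
\frac{d\log|Y|}{d\log\vr}\ge b-c\Big(\Pi+\vr+\frac\Pi\vr\Big),
\qquad \Pi\le\vr\le1 .
\]
The error term has a bounded integral with respect to $d\vr/\vr$. Therefore
$|Y(\Pi)|\le c\,\Pi^b$.

For $\vr\le\Pi$ we use the variable $\xi=\Pi/\vr\ge1$. Now (\ref{Y}) gives
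\[
\frac{d|Y_1|}{d\xi}\le\frac{c|Y_2|}{\xi}+\frac{c|Y_1|}{\xi^2},\qquad
\frac{d|Y_2|}{d\xi}\le-|Y_2|+\frac{c(|Y_1|+|Y_2|)}{\xi}.
\]
So $H=|Y_1|+2c|Y_2|/\xi$ satisfies $dH/d\xi\le c'H/\xi^2$ for $\xi\ge2c$. With
Gronwall's inequality on the remaining bounded interval, we get
$H\le c''\,\Pi^b$ for all $\xi\ge1$. In other words,
\[
|X|\le c\,\Pi^b,\qquad |\vr^2Z|\le c\,\Pi^{b+1},\qquad 0<\vr\le\Pi .
\]
Inserting these bounds and (\ref{hor}) into (\ref{green}), we obtain
$|\II(\omega)|\le c\,\Pi^{b-\beta}$. As $\epsilon\to0$ the left side tends to
$|\II|\ne0$. Hence $\beta\ge b$.
\endProof

The corollary follows from Theorems~\ref{thm:delta} to~\ref{thm:growth} with
$m=2$.

\section{Mode stability}
\label{sec:mode}

\begin{defn}
An \emph{outgoing mode} is a complex solution $(\dot g,\dot F)$ of the
linearized equations, proportional to $e^{-i\omega v+im\tp}$, that is smooth up
to the future horizon and has the following behavior at large $r$. Its Cartesian
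components are $e^{-i\omega t_+}$ times functions which, with all their
derivatives under $r\partial_r$ and rotations, are $O(r^n)$ for some fixed $n$.
\end{defn}

\begin{thm}{\bf (Mode stability)}\label{thm:mode}
On an extremal Kerr--Newman black hole with $aQ\ne0$, every outgoing mode with
$\im\omega\ge0$ and $\omega\ne0$ is pure gauge.
\end{thm}

The main step concerns the radial system.

\begin{prop}\label{prop:rad}
Let $\im\omega\geq0$, $\omega\ne0$ and $s=\pm\frac32$, and let $\lambda$ be an
eigenvalue of $\bA(\omega,m)$. Then the outgoing solution $(x,z)$ of
$\RR(s,\tau,\Pi)$ does not satisfy the horizon condition
\begin{equation}
\mathcal E^{-1}(\vr^{2s-1}x,\ \vr^{2s+1}z)\ \text{ is smooth at }\vr=0. \label{H}
\end{equation}
\end{prop}

\subsection{The transformed equation}

Suppose that (\ref{H}) holds. If $\Pi=0$, then $Y^{\rm out}$ is a power of $\vr$
times a smooth function. At a regular singular point this function must be
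holomorphic, which contradicts Lemma~\ref{lem:thr}. So we assume $\Pi\ne0$ from
now on. Both $\arg\tau$ and $\arg\Pi$ lie in $[-\frac\pi2,\frac\pi2]$, and
(\ref{H}) selects the solution that behaves as $e^{-\Pi/\vr}$ times a power.

For $|\arg y|<3\pi/2$ define
\begin{equation}
(\hat x,\hat z)(y)=\int e^{-\tau y\vr}(x,z)\,d\vr .
\end{equation}
The contour leaves $0$ along $\arg\vr=\arg\Pi$ and tends to infinity along
$\arg\vr=-\arg(\tau y)$. The integrand decays exponentially at both ends. So the
transform is holomorphic in $y$, and it replaces $d/d\vr$ by $\tau y$ and $\vr$
by $-\tau^{-1}d/dy$.

Put $b=2s-1-2\tau$ and $q=a^2(\lambda-\nu)/Q$. The system (\ref{rad}) implies
\[
\frac{d}{d\vr}\left[\vr^2z+\Big(\frac{a^2b+q}{Q\tau}-\frac\vr Q\Big)x\right]
=\Big(\Pi+\frac{bq+q^2/a^2}{\tau}\Big)z+\frac{(2s-1)a^2}{Q}\,x .
\]
We transform this identity and the first equation of (\ref{rad}). With
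$\hat g=-a^2\tau\hat x/Q$ and $1+\gamma=a^{-2}$, the result is
\begin{align*}
\hat z'-q\hat z&=(y+\gamma)\hat g,\\
(y-1)(\hat g'+q\hat g)+\Big(1-b+\frac{2s-1}{y}\Big)\hat g
&=\Big(\frac{\tau\Pi+bq+q^2/a^2}{y}-q^2\Big)\hat z .
\end{align*}
Elimination of $\hat g$ gives
\begin{multline}
\hat z''-q^2\hat z
+\Big(\frac{2\tau+1}{y-1}-\frac{2s-1}{y}-\frac1{y+\gamma}\Big)(\hat z'-q\hat z)\\
=\frac{y+\gamma}{y-1}\Big(\frac{\tau\Pi+bq+q^2/a^2}{y}-q^2\Big)\hat z .
\label{zhat}
\end{multline}
Now set $\mathsf f=(y-1)^\tau\hat z$ and substitute
$q=a^2\big((\lambda-s/Q)/Q+\tau\big)$. The terms odd in $(\omega,m)$ cancel, and
we obtain
\begin{equation}
(w\mathsf f')'+\frac{w\,\mathcal V}{y(y-1)}\,\mathsf f=0,\qquad
w=\frac{(y-1)\,y^{1-2s}}{y+\gamma}, \label{whit}
\end{equation}
where
\begin{gather}
\mathcal V=\omega^2\mathcal V_2-4am\omega(y+\gamma)
-\Big(\lambda-\frac sQ\Big)\Big(\lambda+\frac sQ-c(y)\Big),\\
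\mathcal V_2=4\Big(\frac y{y-1}+(1+a^2)y+\gamma\Big),\qquad
c(y)=\frac{Q}{a^2y+Q^2}.
\end{gather}
On the interval $y>1$ we have $w>0$ and $0<c(y)\le Q$.

Next we determine the behavior at infinity. On the ray
$\arg y=-\arg\tau-\arg\Pi$ the contour is straight, and the integrand is bounded
by $\exp(-|\tau y||\vr|-|\Pi|/|\vr|)$ times powers of $|\vr|$. Hence $\hat z$
decays exponentially in $\sqrt{|y|}$ on this ray. In the variable $\sqrt y$,
equation (\ref{whit}) has an irregular singular point of rank one at infinity,
with exponential factors $\exp(\pm2\sqrt{\tau\Pi y})$. So $\mathsf f$ is a
multiple of the recessive solution, and its expansion persists on the positive
axis:
\begin{equation}
\mathsf f\sim{\rm const}\cdot y^{n}\exp\big(-2\sqrt{\tau\Pi y}\big),\qquad
\arg\sqrt{\tau\Pi}=\tfrac12(\arg\tau+\arg\Pi). \label{asym}
\end{equation}
This expansion can be differentiated.

\subsection{Proofs}

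\Proof{ of Proposition \ref{prop:rad}} It is enough to show that $\hat z=0$ for
$y>1$. Then $\hat z$ vanishes identically, so $z=0$ by uniqueness for the
Laplace transform along $\arg\vr=\arg\Pi$. The second equation of (\ref{rad})
then gives $x=0$, which contradicts (\ref{out}).

First let $\im\omega>0$, and let $S$ be a unit eigenfunction. Since
$\bA=\bA_0+\omega B$, for each $y$ we have
\[
\Big(\lambda-\frac sQ\Big)\Big(\lambda+\frac sQ-c\Big)
=p_0+\omega p_1+\omega^2\|BS\|^2,
\]
where $p_1$ is real and
$p_0=\langle(\bA_0-s/Q)(\bA_0+s/Q-c)S,S\rangle$. We claim that $p_0\ge0$. Note
$s/Q=\pm\mu$. On the eigenvalue $\lambda_0=-\mu$ the polynomial defining $p_0$
takes the value $c(\mu+s/Q)\ge0$. On any other eigenvalue it is at least
$(|\lambda_0|+\mu)(|\lambda_0|-\mu-c)$. This is positive by
Lemma~\ref{lem:ang}(i), because
\[
(\mu+c)^2\le\mu^2+3+Q^2<\mu^2+4 .
\]
In addition, $\mathcal V_2>4\gamma+a^2\ge\|BS\|^2$ by Lemma~\ref{lem:ang}(ii).

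Multiply (\ref{whit}) by $\bar\omega\bar{\mathsf f}$, integrate over
$(1,\infty)$, and take the imaginary part. There is no boundary term at $y=1$,
since $\re\tau>0$, and none at infinity, by (\ref{asym}). The terms linear in
$\omega$ drop out, leaving
\[
\im\omega\int_1^\infty w\left[|\mathsf f'|^2
+\frac{|\omega|^2(\mathcal V_2-\|BS\|^2)+p_0}{y(y-1)}\,|\mathsf f|^2\right]dy=0 .
\]
Hence $\mathsf f=0$.

Now let $\omega$ be real. Then $\lambda$ and $\mathcal V$ are real, so
$\mathcal J=w\im(\bar{\mathsf f}\mathsf f')$ is constant. Letting $y\to1$ gives
$\mathcal J=-2\omega a^2|\hat z(1)|^2$. In the superradiant case
$\omega(\omega-m\Omega)<0$, the function (\ref{asym}) decays exponentially, so
$\mathcal J=0$. In the remaining case its exponential factor is
$\exp(2i\operatorname{sgn}(\omega)\sqrt{|\tau\Pi|y})$, so
$\omega\mathcal J\ge0$. In both cases $\hat z(1)=0$. But $\hat z$ is holomorphic
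at $y=1$, where (\ref{zhat}) has the exponents $0$ and $-2\tau\notin\mathbb Z$.
Hence $\hat z=0$.
\endProof

\Proof{ of Theorem \ref{thm:mode}} In each sector, pair the angular index of
$\psi$ with an eigenfunction of the angular operator. In sector $+$ this gives a
solution of $\RR(\frac32,\tau,\Pi)$. By (\ref{inv}), the fields $\Delta\psi_1$
and $\Delta^2\psi_2$ are regular on the horizon. The change from $(t_+,\phi_+)$
to $(v,\tp)$ contributes the factor $\mathcal E$, so (\ref{H}) holds. The
condition at large $r$ excludes the factor $e^{\tau\vr}$, so the solution is a
multiple of the outgoing one.

In sector $-$ we get a solution of $\RR(\frac32,-\tau,-\Pi)$ that is smooth at
$\vr=0$. The map (\ref{map}) turns it into a multiple of the outgoing solution
of $\RR(-\frac32,\tau,\Pi)$ that satisfies (\ref{H}).

By Proposition~\ref{prop:rad} both solutions vanish. Induction along Jordan
chains shows that the pairing of $\psi$ with every root vector vanishes. Then
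$\psi=0$ by Lemma~\ref{lem:ang}(iii), and so $W_+=W_-=0$. The complex conjugate
of a mode is again a mode, so this holds for the real and imaginary parts
separately.

Thus both principal null directions of the perturbed electromagnetic field are
geodesic and shear-free to first order. For a non-null Einstein--Maxwell field
with this property, Maxwell's equations imply that
$\phi_1^{-1/2}o_{(A}\iota_{B)}$ is a Killing spinor, and its divergence $\xi$ is
a complex Killing vector \cite{WP,HS}. The Killing spinor equation also shows
that $\xi$ contracted with the anti-self-dual part of $F$ is a constant multiple
of $d\phi_1^{1/2}$. So $\xi$ preserves this part of $F$. Since $\xi$ preserves
the Ricci tensor, it preserves the self-dual part too. All of these are
differential identities, so they hold to first order in the perturbation.

On the background, $\xi$ can be normalized to the stationary Killing vector.
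Linearizing $\pounds_\xi(g,F)=0$ therefore gives
\[
-i\omega\,(\dot g,\dot F)+\pounds_{\dot\xi}(g,F)=0 .
\]
The vector field $\dot\xi$ is a local expression in the perturbation, so it is
smooth up to the horizon. Since $\omega\ne0$, the mode is pure gauge.
\endProof

\section{Concluding remarks}
\label{sec:concl}

Theorem~\ref{thm:mode} carries mode stability of the Kerr--Newman family to its
rotating, charged extremal boundary. The results of Sec.~\ref{sec:cons} show
that on this boundary mode stability does not imply boundedness. They also show
that the Reissner--Nordstr\"om end of the extremal family is special, since an
arbitrarily small rotation already makes undifferentiated gauge-invariant
components unbounded.

Several questions remain. We have proved lower bounds only. We expect that the
exponential alternative in Theorem~\ref{thm:growth} never occurs, but deducing
this from Theorem~\ref{thm:mode} would require high-frequency estimates that we
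have not given. We have not proved that the rate in (\ref{growth}) is sharp, nor
determined which components of $W_-$ attain it. Stationary perturbations, which
include variations of the black hole parameters, have not been classified here.

Finally, it would be interesting to know whether the charge $\II$ has a
counterpart for the nonlinear Einstein--Maxwell equations, and whether it forces
the curvature to grow on horizons that settle down to a rotating extremal black
hole.

\end{document}
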